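# Uniform boundedness outside a set of size $X^\varepsilon$, and sharp averages of preperiodic points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Morton–Silverman bound and the dynamical Lang bound, with constants depending on $\varepsilon$, hold for all but $O(X^\varepsilon)$ conjugacy classes of rational maps of degree $d$ and height at most $X$. The result is unconditional and uniform over number fields of bounded degree. In particular, Poonen's conjecture has $O(X^\varepsilon)$ counterexamples of height at most $X$. For the polynomial family of Le Boudec and Mavraki, we improve in every degree the best known estimate, due to Lee, for the average number of rational preperiodic points. We also determine the typical size of every dynamical successive minimum when $d\ge3$.

## 1. Introduction

Fix $d\ge2$. Let $H$ be the absolute multiplicative Weil height and $h=\log H$. The height of a rational map $f\in\mathrm{Rat}_d\subset\mathbb P^{2d+1}$ is the height of its coefficient vector. Its canonical height is $\hat h_f$.

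Following Le Boudec and Mavraki [LM], let $\mathscr P_d(X)$ be the set of polynomials
$$\psi(z)=\frac{a_dz^d+a_{d-2}z^{d-2}+\dots+a_0}{a_0},$$
where $(a_d,a_{d-2},\dots,a_0)\in\mathbb Z^d$ is primitive, $a_d\neq0$, $a_0>0$ and $H(\psi)=\max|a_i|\le X$. Möbius inversion gives
$$\#\mathscr P_d(X)=\frac{2^{d-1}}{\zeta(d)}X^d+O(X^{d-1}),\tag{1}$$
with an extra factor $\log X$ in the error when $d=2$. Let $\mathrm{Prep}(\psi)$ be the set of preperiodic points of $\psi$ in $\mathbb Q$, and put
$$A_d(X)=\sum_{\psi\in\mathscr P_d(X)}\#\mathrm{Prep}(\psi),\qquad M_d(X)=\frac{A_d(X)}{\#\mathscr P_d(X)}.$$

### Previous results

Morton and Silverman [MS] conjecture that a map of degree $d$ over a number field $K$ has a number of $K$-rational preperiodic points bounded in terms of $d$ and $[K:\mathbb Q]$. The dynamical Lang conjecture [Si, Conjecture 4.98], in the form used in [LM], predicts that $\hat h_\psi(z)\gg\log H(\psi)$ for non-preperiodic $z\in\mathbb Q$. Both are open even for quadratic polynomials over $\mathbb Q$.

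Benedetto's theorem [Be] gives $\#\mathrm{Prep}(\psi)\ll1+\log H(\psi)$. Looper [Lo] has conditional results for all polynomials. Zhang [Zh] recently proved uniform boundedness for $z^d+c$ over each number field when $d\ge4$, and over those not containing $\sqrt{-3}$ when $d=3$.

The main theorem of [LM] is $M_d(X)\ll X^{-\vartheta_d+\varepsilon}$, where $\vartheta_2=1/2$ and $\vartheta_d=2(d+1)/(5d+1)$ for $d\ge3$. The authors conjectured that $M_d(X)\sim\gamma_d/X$. Olechnowicz [Ol] obtained this conditionally for $d=2$. Lee [Le] then proved it for all $d$, with explicit constants $\gamma_d>0$:
$$M_d(X)=\frac{\gamma_d}X+\begin{cases}O(X^{-3/2}\log X),&d=2,\\O(X^{-3/2}),&d=3,\\O(X^{-2+\varepsilon}),&d\ge4.\end{cases}\tag{2}$$

Lee's proof bounds $\#\mathrm{Prep}(\psi)$ by a constant outside $O(X^{d-2+\varepsilon})$ members of $\mathscr P_d(X)$ if $d\geq3$, and outside $O(X^{1/2})$ members if $d=2$. For the Lang bound, the exceptional-set estimates of [LM] save at most a factor $X^{1/2}$ over the trivial bound $X^d$. To my knowledge, these are the best previous bounds on the exceptional sets.

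### New results

Call two pairs $(f,z),(f',z')\in\mathrm{Rat}_d(\overline{\mathbb Q})\times\mathbb P^1(\overline{\mathbb Q})$ *conjugate* if $(f',z')=(\nu f\nu^{-1},\nu(z))$ for some $\nu\in\mathrm{PGL}_2(\overline{\mathbb Q})$.

**Theorem A.** *Let $d\ge2$, $e\ge1$ and $\varepsilon>0$. There are $N$ and $\kappa>0$, depending only on $d,e,\varepsilon$, with the following property. For $X\ge3$, the pairs $(f,z)$ such that*
$$[\mathbb Q(f,z):\mathbb Q]\le e,\qquad H(f)\le X,\qquad \hat h_f(z)\le\kappa\log X,$$
*and such that the forward orbit of $z$ has more than $N$ points, lie in $O_{d,e,\varepsilon}(X^\varepsilon)$ conjugacy classes.*

The orbit may be finite or infinite, so the theorem addresses both conjectures.

**Corollary B.** *Let $d,e,\varepsilon,\kappa$ be as above. There is $N'=N'(d,e,\varepsilon)$ such that the following hold.*

1. *Outside $O(X^\varepsilon)$ conjugacy classes, every $f\in\mathrm{Rat}_d(K)$ with $[K:\mathbb Q]\le e$ and $H(f)\le X$ has at most $N'$ preperiodic points in $\mathbb P^1(K)$, and satisfies $\hat h_f(z)>\kappa\log X$ at every other $z\in\mathbb P^1(K)$. The exceptional classes do not depend on $K$.*
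2. *The same conclusions hold over $\mathbb Q$ for all but $O(X^\varepsilon)$ members of $\mathscr P_d(X)$. Moreover, for every subset $\mathscr E\subset\mathscr P_d(X)$,*
$$\sum_{\psi\in\mathscr E}\#\mathrm{Prep}(\psi)\ll_{d,\varepsilon}\#\mathscr E+X^\varepsilon.\tag{3}$$

It is conjectured in [FPS] that $z^2+c$, with $c\in\mathbb Q$, has no rational cycle of length greater than $3$. Poonen [Po] classified the rational preperiodic points of the maps with no such cycle.

**Corollary C.** *For every $\varepsilon>0$, only $O_\varepsilon(X^\varepsilon)$ numbers $c\in\mathbb Q$ with $H(c)\le X$ give a map $z^2+c$ with a rational cycle of length greater than $3$.*

We next improve (2) in every degree. Put
$$E(t)=\sum_{n\le t}\frac{\varphi(n)}n-\frac t{\zeta(2)},$$
$$I=\mathrm{vol}\{(x,y,v)\in\mathbb R^3:0<y\le1,\ |xv|\le1,\ |(x-y)v-x^2|\le1\}.$$

**Theorem D.** *We have $0<I<\infty$, and*
$$\begin{aligned}
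M_2(X)&=\frac{\gamma_2}X+(1+\sqrt5)\,\zeta(2)\,\frac{E(\sqrt X)}{X^{3/2}}+O(X^{-3/2}),\\
M_3(X)&=\frac{\gamma_3}X+\frac{\zeta(3)\zeta(1/2)\,I}{4\zeta(2)\zeta(3/2)}\,X^{-3/2}+O(X^{-5/3}\log^2X),\\
M_4(X)&=\frac{\gamma_4}X+O(X^{-2}\log^{13}X),\\
M_d(X)&=\frac{\gamma_d}X+O_d(X^{-2})\qquad(d\ge5).
\end{aligned}$$

For $d=2$, the error is thus governed by the classical totient error term. By the bounds of Walfisz [Wa] and Montgomery [Mon] for $E$, the quantity $X^{3/2}(M_2(X)-\gamma_2/X)$ is $O((\log X)^{2/3}(\log\log X)^{4/3})$ and also $\Omega_\pm(\sqrt{\log\log X})$. For $d=3$ the secondary term is negative, since $\zeta(1/2)<0$. For $d\ge5$ the error is optimal, since $M_d$ is constant between consecutive integers. For $d=4$ it is optimal up to the logarithms.

Finally, recall the dynamical successive minima of [LM, Definition 1.3]. A point of $\mathbb Q^m$ is *independent* if it lies on no hypersurface of $\mathbb A^m_{\overline{\mathbb Q}}$ that $(\psi,\dots,\psi)$ maps into itself. Then $\lambda_m(\psi)$ is the minimum of $\max_i\hat h_\psi(z_i)$ over independent points $(z_1,\dots,z_m)$.

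**Theorem E.** *Let $d\ge3$ and $m\ge2$. All but $o(X^d)$ members of $\mathscr P_d(X)$ satisfy*
$$\lambda_1(\psi)=\frac{\log X}{d(d-1)}+O_d(\log\log X),\qquad \lambda_m(\psi)=\frac{\log X}{d-1}+O_{d,m}(\log\log X).$$

Hence $\lambda_m/\lambda_1\to d$ in probability. Theorems 1.2 and 1.4 of [LM] give the first formula with error $\varepsilon\log X$, and place the ratio only between $d(d-1)/(d+3)-\varepsilon$ and $d+\varepsilon$.

The conjectures themselves are not proved here. The constants $N$ and $\kappa$ depend on $\varepsilon$ and are not made explicit.

### Method

The determinant method covers the rational points of a variety of large degree by few divisors. Ellenberg, Lawrence and Venkatesh [ELV] iterate it to obtain $X^\varepsilon$ bounds for integral points, using étale covers to raise the degree at each step. We borrow their induction, but raise the degree by iterating the dynamics. Lee [Le] had applied the determinant method to one surface, built from the sixth iterate of $z^2+c$.

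The new point is that iteration raises the degree of *every* subvariety that contains long orbits, uniformly among subvarieties of bounded degree. The points being counted keep height at most $X^C$, with $C$ independent of the number of iterations.

Implied constants may depend on $d,e,\varepsilon$ throughout. We write $\tau$ for the divisor function.

## 2. Proof of Theorem A

We use three known results.

**(H) Height comparison** [CS, Theorem 3.1]. For all $f\in\mathrm{Rat}_d(\overline{\mathbb Q})$ and $z\in\mathbb P^1(\overline{\mathbb Q})$, we have $|\hat h_f(z)-h(z)|\ll_d1+h(f)$.

**(N) Baker's theorem** [Ba]. Let $F$ be the function field of a complex curve and let $g\in\mathrm{Rat}_d(F)$. Suppose that some point of $\mathbb P^1(F)$ has canonical height zero and infinite orbit. Then $g$ is conjugate, over a finite extension of $F$, to a map in $\mathrm{Rat}_d(\mathbb C)$.

**(D) The determinant method** ([Br, Theorem 1]; see [ELV, §2] for this uniform form). Let $Y\subset\mathbb P^s_{\overline{\mathbb Q}}$ be irreducible of dimension $k\ge1$ and degree $\Delta$. Let $\eta>0$ and $B\geq 1$. The points of $Y\cap\mathbb P^s(\mathbb Q)$ of height at most $B$ lie on
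$$O\big(B^{(k+1)\Delta^{-1/k}+\eta}\big)$$
hypersurfaces of degree $O(1)$, none containing $Y$. The constants depend only on $s,\Delta,\eta$.

The references for (D) assume that $Y$ is defined over $\mathbb Q$. Otherwise one hypersurface suffices. Indeed, the rational points then lie on a Galois conjugate $Y'\ne Y$, and $Y'$ is cut out set-theoretically by forms of degree $\Delta$.

### 2.1. Degree growth on curves

Let
$$V=\{g\in\mathrm{Rat}_d:g(0)=1,\ g(1)=\infty\}.$$
This is an open subset of a linear space, which we identify over $\mathbb Q$ with $\mathbb P^r$, where $r=2d-1$. Define $\omega_i:V\to\mathbb P^1$ by $\omega_i(g)=g^i(0)$. This map is given by two integral forms of degree $m_i=(d^i-1)/(d-1)$ with no common zero on $V$. Let $V_n\subset V$ be the open set where $\omega_0,\dots,\omega_n$ take distinct values.

For an irreducible curve $C\subset\mathbb P^r$ meeting $V$, let $\deg(\omega_i|_C)$ be the degree of the rational map $C\dashrightarrow\mathbb P^1$. A constant map has degree $0$.

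**Lemma 1.** *For all $D,M\ge1$ there is $n$ with the following property. If an irreducible curve $C\subset\mathbb P^r_{\mathbb C}$ of degree at most $D$ meets $V_n$, then $\deg(\omega_i|_C)>M$ for some $i\le n$.*

*Proof.* The irreducible curves of degree at most $D$ form a constructible subset of a finite union of Chow varieties. Let $T_n$ be the set of those curves that meet $V_n$ and satisfy $\deg(\omega_i|_C)\le M$ for all $i\le n$.

In characteristic zero, $\deg(\omega_i|_C)\le M$ holds exactly when the restriction of $\omega_i$ to $C\cap V$ is constant or has all fibres of size at most $M$. So $T_n$ is constructible, by Chevalley's theorem. Clearly $T_{n+1}\subset T_n$.

Suppose that every $T_n$ is nonempty. Their Zariski closures stabilize at a nonempty closed set $Z$, and each $T_n$ contains a dense open subset of $Z$. By Baire's theorem, some complex curve $C$ lies in every $T_n$.

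Let $F=\mathbb C(C)$, and let $g\in V(F)$ be the generic point of $C$. The Weil height of a point of $\mathbb P^1(F)$ is its degree as a map. Thus the points $g^i(0)$ are distinct and have height at most $M$. In particular $0$ has canonical height zero and infinite orbit.

By (N), there are a finite extension $F'/F$ and $\nu\in\mathrm{PGL}_2(F')$ such that $g_0=\nu g\nu^{-1}$ has constant coefficients. Put $w=\nu(0)$. The points $g_0^i(w)=\nu(g^i(0))$ have bounded degree, and their degrees are $d^i\deg w$. Hence $w$ is constant.

It follows that $\nu(0)=w$, $\nu(1)=g_0(w)$ and $\nu(\infty)=g_0^2(w)$ are constant. So $\nu\in\mathrm{PGL}_2(\mathbb C)$, and $g$ has constant coefficients. This is impossible for the generic point of a curve. ∎

### 2.2. Degree growth in all dimensions

To treat algebraic points, we work on $P=(\mathbb P^r)^e$ and measure degrees in the Segre embedding.

View points of $\mathbb P^a$ as linear forms up to scaling, and let $\pi_a$ send $e$ such forms to their product. This is a symmetric morphism from $(\mathbb P^a)^e$ to a projective space. It is given by multilinear forms over $\mathbb Z$. By unique factorization, its fibres have at most $e!$ points.

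Define $\Psi_i:V^e\to\mathbb P^s$ by composing
$$(g_1,\dots,g_e)\longmapsto\Big(\pi_r(g_1,\dots,g_e),\ \pi_1\big(\omega_i(g_1),\dots,\omega_i(g_e)\big)\Big)$$
with the Segre embedding. Here $s$ depends only on $d$ and $e$. The map $\Psi_i$ is symmetric, and its fibres have at most $e!$ points. It is given by integral forms of multidegree $(1+m_i,\dots,1+m_i)$ with no common zero on $V^e$.

**Lemma 2.** *Let $D,M,n$ be as in Lemma 1. Let $W\subset P_{\overline{\mathbb Q}}$ be an irreducible closed subvariety of dimension $k\ge1$ and degree at most $D$ that meets $V_n^e$. Then, for some $i\le n$, the closure $Y_i$ of $\Psi_i(W\cap V^e)$ has dimension $k$ and satisfies*
$$M/e!\le\deg Y_i\le(1+m_n)^kD.$$

*Proof.* Let $\widetilde W$ be the closure of the graph over $W\cap V_n^e$ of all the maps $\omega_i\circ\mathrm{pr}_j$, for $i\le n$ and $j\le e$. It is projective and birational to $W$. On $\widetilde W$, put
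$$L_j=\mathrm{pr}_j^*\mathcal O(1),\qquad L=\sum_jL_j,\qquad R_{ij}=(\omega_i\circ\mathrm{pr}_j)^*\mathcal O(1).$$
These classes are base-point-free, hence nef, and $L^k=\deg W$.

Each $\Psi_i$ extends to a morphism $\widetilde W\to Y_i$ that is generically finite, of some degree $\delta_i\le e!$. Therefore $\dim Y_i=k$ and
$$\delta_i\deg Y_i=\Big(L+\sum_jR_{ij}\Big)^k.\tag{4}$$

Since $\omega_i$ is given by forms of degree $m_i$, the class $m_iL_j-R_{ij}$ is effective. So the nef class $(1+m_i)L$ exceeds the nef class in (4) by an effective class. Hence (4) is at most $(1+m_i)^kL^k$, which gives the upper bound for every $i\le n$.

For the lower bound, cut $W$ by $k-1$ general hyperplanes. The section has dimension one and meets $W\setminus V_n^e$ in a finite set. Choose a component $C'$; it has degree at most $D$. Its strict transform $\widetilde C$ is a component of an effective $1$-cycle of class $L^{k-1}$.

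Some projection $\mathrm{pr}_j$ is nonconstant on $C'$. Its image $C$ is a curve of degree at most $D$ meeting $V_n$. Lemma 1 gives $i\le n$ with $\deg(\omega_i|_C)>M$. By nefness, for this $i$ the right side of (4) is at least
$$L^{k-1}\cdot R_{ij}\ \ge\ \widetilde C\cdot R_{ij}\ \ge\ \deg(\omega_i|_C)>M.\qquad∎$$

### 2.3. Counting

Consider the points $g\in V_N(\overline{\mathbb Q})$ of degree exactly $e$ such that
$$H(g)\le B,\qquad H(\omega_i(g))\le B\quad(0\le i\le N).$$
Let $S_N(B)\subset V_N^e$ be the set of tuples that list the Galois conjugates of such a point $g$, in any order. These sets decrease as $N$ increases.

**Proposition 3.** *For all $k\ge0$, $D\ge1$ and $\varepsilon>0$ there is $N$ such that*
$$\#(W\cap S_N(B))\ll_{d,e,k,D,\varepsilon}B^\varepsilon\qquad(B\ge1)$$
*for every irreducible closed $W\subset P_{\overline{\mathbb Q}}$ of dimension $k$ and degree at most $D$.*

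*Proof.* We use induction on $k$. The case $k=0$ is trivial.

Let $k\ge1$ and $\eta=\varepsilon/(8e)$. Choose $M$ with $(k+1)(M/e!)^{-1/k}\le\eta$, and let $n$ be given by Lemma 1. We shall take $N\ge n$, so we may assume that $W$ meets $V_n^e$. Choose $i\le n$ as in Lemma 2.

The map $\Psi_i$ is symmetric and defined over $\mathbb Q$. It therefore sends $W\cap S_n(B)$ into $Y_i\cap\mathbb P^s(\mathbb Q)$. By the definition of $S_n(B)$ and the multilinearity of $\pi_r$ and $\pi_1$, the images have height $O(B^{2e})$.

By (D), the images lie on $O(B^{4e\eta})=O(B^{\varepsilon/2})$ hypersurfaces of bounded degree, none containing $Y_i$. The constants are uniform in $W$, because Lemma 2 also bounds $\deg Y_i$ from above.

Pull each hypersurface back by the forms defining $\Psi_i$. This gives a form of bounded multidegree that does not vanish identically on $W$. By Bézout's theorem, $W\cap S_n(B)$ is then covered by $O(B^{\varepsilon/2})$ irreducible varieties of dimension $k-1$ and degree at most $D'$. Here $D'$ depends only on $d,e,k,D,\varepsilon$.

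Take $N\ge n$ large enough for the induction hypothesis with parameters $(k-1,D',\varepsilon/2)$. Each covering variety then contains $O(B^{\varepsilon/2})$ points of $S_N(B)$. ∎

*Proof of Theorem A.* For the moment let $N\ge2$ be arbitrary, and put $\kappa=d^{-N}$. Let $(f,z)$ satisfy the hypotheses and write $z_i=f^i(z)$. The points $z_0,\dots,z_N$ are distinct. For $i\le N$ we have $\hat h_f(z_i)=d^i\hat h_f(z)\le\log X$, so (H) gives $h(z_i)\ll_d\log X$.

Let $\nu$ be the Möbius map sending $z_0,z_1,z_2$ to $0,1,\infty$. Its matrix entries are multilinear in the homogeneous coordinates of these three points, so $h(\nu)\ll_d\log X$.

Put $g=\nu f\nu^{-1}$. Then $g\in V_N$ is defined over $\mathbb Q(f,z)$, the pair $(f,z)$ is conjugate to $(g,0)$, and $\omega_i(g)=\nu(z_i)$. Consequently
$$H(g)\le X^C,\qquad H(\omega_i(g))\le X^C\quad(i\le N),$$
where **$C$ depends only on $d$, and not on $N$**.

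Now choose $N$ by Proposition 3, applied with $W=P$ and exponent $\varepsilon/C$, for each of the degrees $1,\dots,e$. Taking $B=X^C$ leaves $O(X^\varepsilon)$ possibilities for $g$. ∎

## 3. Proofs of the corollaries

*Proof of Corollary B.* A point whose orbit has at most $N$ elements solves $f^i(z)=f^j(z)$ for some $0\le i<j\le N$. The number of such points is at most some $N'$ depending only on $d$ and $N$. Discarding the maps that occur in Theorem A proves part 1.

For part 2, it suffices to show that distinct pairs in $\mathscr P_d(X)\times\mathbb Q$ are not conjugate. Suppose that $\psi'=\nu\psi\nu^{-1}$. The point $b=\nu^{-1}(\infty)$ satisfies $\psi^{-1}(b)=\{b\}$.

If $b\ne\infty$, then $\psi=b+\alpha(z-b)^d$. The vanishing coefficient of $z^{d-1}$ forces $b=0$, contradicting $\psi(0)=1$. So $\nu$ is affine. The coefficients of $z^{d-1}$ now give $\nu(0)=0$, and $\psi(0)=\psi'(0)=1$ gives $\nu(1)=1$. Hence $\nu$ is the identity.

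Theorem A therefore bounds the number of pairs themselves. In (3), orbits of size at most $N$ contribute at most $N'\#\mathscr E$, and longer orbits contribute $O(X^\varepsilon)$. ∎

For $c\in\mathbb Q^\times$, the map $cz^2+1$ has height $H(c)$ and is conjugate over $\mathbb Q$ to $f_c=z^2+c$. We use this to identify $\mathscr P_2(X)$ with $\{c\in\mathbb Q^\times:H(c)\le X\}$.

*Proof of Corollary C.* By the preceding proof, only $O(X^\varepsilon)$ parameters have a rational cycle of length greater than $N=N(\varepsilon)$.

For $n\ge4$, the dynatomic curve classifying points of period $n$ for $f_c$ is geometrically irreducible of genus at least $2$. This follows from the work of Bousch and Morton; see [Mor] and [Si, §4.2]. By Faltings's theorem [Fa], the periods $4\le n\le N$ occur for only finitely many $c\in\mathbb Q$. ∎

## 4. Theorem D for $d=2$

We first reduce to four curves. Lee [Le, §3] obtains the same reduction by a different argument.

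Suppose that $z\in\mathbb Q$ is preperiodic for $f_c$, and that neither $z$ nor $-z$ is periodic of period at most $2$. Then one of the following holds.

- The map $f_c$ has a rational cycle of length at least $4$. Corollary C applies.
- It has a rational $3$-cycle. Then $c$ is a value, at a rational point, of a fixed rational function of degree $6$ [Po, Theorem 1].
- Some rational $z'$ satisfies $f_c(z')=-w$, where $w$ has period $1$ or $2$. Then either $c=w-w^2$ and $z'^2=w^2-2w$, or $c=-w^2-w-1$ and $z'^2=w^2+1$. Parametrizing the two conics shows that $c$ is a value of one of two fixed rational functions of degree $4$.

A fixed rational function of degree $n$ takes $O(X^{2/n})$ values of height at most $X$ at rational points. So these cases involve $O(X^{1/2})$ parameters. By (3), they contribute $O(X^{1/2})$ to $A_2(X)$.

The remaining pairs $(c,z)$ are the rational points of the four curves $-c=z^2\pm z+j$, with $j\in\{0,1\}$. These curves meet in finitely many points. Put $R=\sqrt X$. Then
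$$A_2(X)=2n_0(R)+2n_1(R)+O(R),\tag{5}$$
where $n_j(R)$ counts coprime integers $x,y$ with $1\le y\le R$ and $|x^2+xy+jy^2|\le R^2$.

Put $w_j(t)=\sqrt{4+(1-4j)t^2}$. For given $y$, the integer $x$ ranges over the interval with endpoints $\frac12(-y\pm Rw_j(y/R))$. The function $w_j$ is smooth on $[0,1]$, and $w_j''$ does not vanish there.

Van der Corput's estimate (see [Kr]) gives $\sum_{1\le y\le R}(\{F(y)\}-\frac12)\ll R^{2/3}$ whenever $|F''|\asymp1/R$ on $[0,R]$. So the count without the coprimality condition is
$$R\sum_{y\le R}w_j(y/R)+O(R^{2/3}).$$
Möbius inversion and partial summation now give
$$\begin{aligned}n_j(R)&=R\sum_{y\le R}\frac{\varphi(y)}yw_j(y/R)+O(R)\\&=\frac{R^2}{\zeta(2)}\int_0^1w_j+Rw_j(1)E(R)-\int_0^RE(t)\,w_j'(t/R)\,dt+O(R).\end{aligned}\tag{6}$$

We have $E(t)=-\sum_{n\ge1}\mu(n)\{t/n\}/n$ and $|\sum_{n\le t}\mu(n)/n|\le1$. Therefore
$$\int_0^tE=-\sum_{n\le t}\frac{\mu(n)}n\Big(\frac t2+O(n)\Big)+O\Big(\sum_{n>t}\frac{t^2}{n^2}\Big)=O(t).$$
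Integration by parts shows that the last integral in (6) is $O(R)$. Since $w_0(1)=\sqrt5$ and $w_1(1)=1$, (5) becomes
$$A_2(X)=\frac{2\gamma_2}{\zeta(2)}X+2(1+\sqrt5)\sqrt X\,E(\sqrt X)+O(\sqrt X).$$
Here
$$\gamma_2=\int_0^1(w_0+w_1)=\frac{1+\sqrt5}2+2\log\frac{1+\sqrt5}2+\frac{2\pi}{3\sqrt3},$$
in agreement with [Ol, Le]. Dividing by (1) finishes the proof. ∎

## 5. Theorem D for $d\ge3$

### 5.1. Known inputs

Write $\hat h_\psi=\sum_vG_v$ as a sum of local canonical heights. Each $G_v$ is nonnegative and satisfies $G_v\circ\psi=dG_v$. For $d\ge3$ and $\psi\in\mathscr P_d(X)$, [LM, Lemmas 2.1–2.3] give
$$G_p(z)=\log|z|_p+\tfrac1{d-1}\log|a_d/a_0|_p\qquad\text{if }|z|_p>|a_d|_p^{-1/2},\tag{7}$$
$$G_p(z)\ge\log^+|z|_p+\tfrac12\log|a_d|_p,\qquad G_\infty(z)\ge\log^+|z|-\log\big(d\sqrt{X/|a_d|}\big).\tag{8}$$

Suppose that some rational preperiodic points are written as $x_i/q$, with least common denominator $q$. Put $T=\max(q,\max_i|x_i|)$. All local heights vanish at these points, so (8) yields
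$$a_d=q^2u,\qquad u\in\mathbb Z,\qquad 0<|u|\le d^2X/T^2.\tag{9}$$
In particular $T\le d\sqrt X$.

Let $F_d(X)$ count the pairs $(\psi,z)\in\mathscr P_d(X)\times\mathbb Q$ with $\psi(z)=z$. For $j\in\{0,1\}$, let $J_{d,j}(X)$ count the $\psi\in\mathscr P_d(X)$ with $\psi(1)=j$.

We use the following estimates of Lee [Le, §2]. For $d\ge4$,
$$F_d(X)+J_{d,1}(X)+2J_{d,0}(X)=\frac{2^{d-1}\gamma_d}{\zeta(d)}X^{d-1}+O(X^{d-2}),\tag{10}$$
with an extra factor $\log X$ in the error when $d=4$. For $d=3$, there are constants $b_0,b_1$ such that
$$\begin{aligned}A_3(X)&=F_3(X)+2J_{3,1}(X)+2J_{3,0}(X)+O(X^{1+\varepsilon}),\\ J_{3,j}(X)&=b_jX^2+O(X\log X).\end{aligned}\tag{11}$$

### 5.2. The case $d\ge4$

Call $\psi$ *special* if some rational preperiodic orbit contains two distinct nonzero points.

Recall that $\psi(0)=1$. An orbit with only one nonzero point is therefore a fixed point or the set $\{0,1\}$. The points with such orbits are exactly those counted by the left side of (10). By (1), (3) and (10), it remains to prove the following bound.

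**Proposition 4.** *The number of special $\psi\in\mathscr P_d(X)$ is $O(X^{d-2})$ for $d\ge5$, and $O(X^2\log^{13}X)$ for $d=4$.*

*Proof.* **Step 1: two configurations.** We claim that a special $\psi$ satisfies one of the following.

- **(I)** There are rational preperiodic points $z_1\mapsto z_2\mapsto z_3$, with $z_1,z_2$ distinct and nonzero, and $H(z_3)\le\max(H(z_1),H(z_2))$.
- **(II)** We have $\psi(1)\in\{0,1\}$, and $\psi(z)=0$ for some rational $z\ne0,1$.

Take an orbit with two nonzero points, and let $Z$ be its terminal cycle.

Suppose that $Z$ has at least two nonzero points, and let $w$ be one of largest height. If $\psi(w)\ne0$, take $z_1=w$. Otherwise take $z_2=w$ and let $z_1$ be its predecessor in $Z$; this is nonzero because $Z\ne\{0,1\}$. In both cases (I) holds.

Now suppose that $Z$ is a fixed point or $Z=\{0,1\}$. Put $Z'=Z\cup\{0\}$ if $1\in Z$, and $Z'=Z$ otherwise. The orbit has a last point $z$ outside $Z'$, and $z\ne0$. If $\psi(z)=0$, then (II) holds. Otherwise $\psi^2(z)\in\{0,\psi(z)\}$, and (I) holds with $z_1=z$.

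**Step 2: the middle coefficients.** Fix $a_d$ and $a_0$. Fix also the values of $\psi$ at two distinct nonzero rationals $r_i/s_i$, in lowest terms, of heights $H_1,H_2\ll\sqrt X$.

By Gauss's lemma, two admissible polynomials $a_0\psi$ differ by
$$z(s_1z-r_1)(s_2z-r_2)Q(z),\qquad Q\in\mathbb Z[z],\quad\deg Q\le d-5,$$
where $Q=0$ if $d=4$. By Gelfond's inequality, the coefficients of $Q$ are $O(X/(H_1H_2))$. Hence the number of choices of $a_1,\dots,a_{d-2}$ is
$$\ll\big(X/(H_1H_2)\big)^{d-4}.\tag{12}$$

**Step 3: divisibility of $a_0$.** If $b\in\mathbb Z$ and $z\in\mathbb Q\setminus\{b\}$, then
$$\mathrm{num}(z-b)\ \big|\ a_0\,\mathrm{num}\big(\psi(z)-\psi(b)\big),\tag{13}$$
where $\mathrm{num}$ is the numerator in lowest terms. Indeed, if $p$ divides the left side, then $z\in\mathbb Z_p$. Since $a_0\psi\in\mathbb Z[z]$, we get $|a_0(\psi(z)-\psi(b))|_p\le|z-b|_p$.

In case (II), write $z=x/y$ in lowest terms. Then (13) with $b=0$ gives $x\mid a_0$. By (9), and by (12) applied at $1$ and $z$, this case contributes
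$$\ll X^{d-2}\sum_{x\ne0,\ y\ge1}\frac1{|x|\max(|x|,y)^2}\ll X^{d-2}.$$

In case (I), write $z_i=x_i/q$ and define $T$ as in (9). Applying (13) with $b=0$ and with $b=1$ gives
$$\begin{gathered}x_1\mid a_0q(x_2-q),\qquad x_2\mid a_0q(x_3-q),\\ x_1-q\mid a_0q(x_3-q)\quad\text{if }x_2=q.\end{gathered}\tag{14}$$
The integers $a_0$ satisfying (14) are the multiples of a positive integer $A(q,\mathbf x)\le2T^3$.

Moreover, $T\le H(z_1)H(z_2)H(z_3)\le(H(z_1)H(z_2))^2$. By (9) and (12), case (I) therefore contributes
$$\ll X^{d-2}\sum_{\substack{(q,\mathbf x)\\T\le d\sqrt X}}\frac{T^{-d/2}}{A(q,\mathbf x)}.\tag{15}$$

**Step 4: summation.** Let $Y\ge1$ and $\mathcal L=\log 2Y$. Fix a positive integer $A$. We count the tuples $(q,\mathbf x)$ with $T\le Y$ that satisfy (14) with $a_0=A$.

There are $O(Y^2)$ tuples with $x_2=x_3=q$. If $x_2=q\ne x_3$, then $x_1$ has at most $2\tau(A)\tau(q)\tau(|x_3-q|)$ values. This gives $O(\tau(A)Y^2\mathcal L^2)$ tuples.

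If $x_2\ne q$, then $x_1$ has at most $2\tau(A)\tau(q)\tau(|x_2-q|)$ values. Write $x_2=agk$ with $a,g>0$, $a\mid A$, $g\mid q$ and $k\mid x_3-q$, and put $q=gn$. Then $x_3$ has $O(Y/|k|)$ values. The number of these tuples is thus
$$\ll\tau(A)Y\sum_{a\mid A}\ \sum_{g\le Y}\tau(g)^2\sum_{0<|k|\le Y/(ag)}\frac1{|k|}\sum_{\substack{n\le Y/g\\n\ne ak}}\tau(n)\tau(|ak-n|).$$
By Cauchy–Schwarz and the bound $\sum_{n\le t}\tau(n)^2\ll t\log^3 2t$, the innermost sum is $O(Y\mathcal L^3/g)$. The whole expression is therefore $O(\tau(A)^2Y^2\mathcal L^8)$. It follows that
$$\sum_{T\le Y}\frac1{A(q,\mathbf x)}\ll Y^2\mathcal L^8\sum_{A\le2Y^3}\frac{\tau(A)^2}A\ll Y^2\mathcal L^{12}.$$
Summing over dyadic ranges of $T$, the sum in (15) is $O(1)$ for $d\ge5$ and $O(\log^{13}X)$ for $d=4$. ∎

### 5.3. The case $d=3$

By (11), the secondary term comes from $F_3(X)$. Let $F^*(X)$ be the same count without the primitivity condition on $(a_3,a_1,a_0)$.

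A fixed point $x/y$ in lowest terms, with $y\geq1$, has $x\ne0$ and satisfies $a_3x^3+a_1xy^2+a_0y^2(y-x)=0$. The integer solutions of this equation are
$$a_3=y^2u,\qquad a_1=(x-y)v-x^2u,\qquad a_0=xv\qquad(u,v\in\mathbb Z).$$
We need $uv\ne0$. By changing the sign of $(u,v)$, we may replace the condition $a_0>0$ by $u>0$.

Let $\mathcal K$ be the set of $(x,y,t,v)\in\mathbb R^4$ with
$$y>0,\quad t>0,\quad y^2t\le1,\quad|xv|\le1,\quad|(x-y)v-x^2t|\le1.$$
The height condition says that $(x,y,u/X,v/X)\in\mathcal K$.

On $\mathcal K$ we have $x^2t\le3$, as one sees by treating $|x|\ge y$ and $|x|<y$ separately. It follows that $|yv|\le5$. Thus
$$\max(|x|,y)\le\rho(t,v):=\min\big(\sqrt{3/t},\,5/|v|\big).\tag{16}$$
The slice $t=1$ of $\mathcal K$ has volume $I$. This is finite by (16), and positive because the slice has nonempty interior. By scaling, the slice at $t$ has volume $It^{-1/2}$.

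Let $\ell(x,y,t)$ be the length of the interval $\{v:(x,y,t,v)\in\mathcal K\}$. Let $\Lambda(t)$ be the sum of $\ell(x,y,t)$ over coprime integers $x\ne0$, $y\ge1$. By (16), only $O(X\log2X)$ triples $(x,y,u)$ give a nonempty interval. Counting $v$ first gives
$$F^*(X)=X\sum_{u\ge1}\Lambda(u/X)+O(X\log2X).\tag{17}$$
We split this sum at $U=\lfloor X^{1/3}\rfloor$.

*Large $u$.* For fixed $(x,y)$, the section of $\mathcal K$ in the $(t,v)$-plane is convex. So $\ell(x,y,\cdot)$ is unimodal, and by (16) it is at most $10/\max(|x|,y)$. Only pairs with $\max(|x|,y)\le\sqrt{3X/U}$ contribute when $u\ge U$. Comparing sums with integrals gives
$$\sum_{u>U}\Lambda(u/X)=\int_U^\infty\Lambda(u/X)\,du+O\big(\sqrt{X/U}\big).\tag{18}$$

*Small $u$.* Let $0<t\le1$. For fixed $v$, the section of $\mathcal K$ in the $(x,y)$-plane is semialgebraic of bounded complexity. It lies in a box of side $O(\rho)$, where $\rho=\rho(t,v)$.

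If $|v|\le5$, then $\rho\ge1$. Davenport's lemma [Da] and Möbius inversion show that the section contains $\mathrm{area}/\zeta(2)+O(\rho\log2\rho)$ coprime pairs with $x\ne0$. If $|v|>5$, the section contains no such pair and has area $O(v^{-2})$. Integrating over $v$ gives
$$\Lambda(t)=\frac I{\zeta(2)}t^{-1/2}+O\big(\log^2(2/t)\big).$$
Since $\sum_{u\le U}u^{-1/2}=2\sqrt U+\zeta(1/2)+O(U^{-1/2})$, we obtain
$$\sum_{u\le U}\Lambda(u/X)=\int_0^U\Lambda(u/X)\,du+\frac{I\zeta(1/2)}{\zeta(2)}\sqrt X+O\big(\sqrt{X/U}+U\log^22X\big).\tag{19}$$

Combining (17), (18) and (19), we have for $X\ge1$
$$F^*(X)=X^2\int_0^1\Lambda(t)\,dt+\frac{I\zeta(1/2)}{\zeta(2)}X^{3/2}+O(X^{4/3}\log^22X).$$
Now use $F_3(X)=\sum_{n\le X}\mu(n)F^*(X/n)$ and (11). For some constant $b$,
$$A_3(X)=bX^2+\frac{I\zeta(1/2)}{\zeta(2)\zeta(3/2)}X^{3/2}+O(X^{4/3}\log^2X).$$
Divide by (1). The leading constant must be $\gamma_3$, by (2). This completes the proof of Theorem D. ∎

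## 6. Proof of Theorem E

Put $\mathcal L=\log X$, and let $a_0'$ be the largest divisor of $a_0$ coprime to $a_d$. After discarding $o(X^d)$ polynomials, we may assume that

- $a_0\ge X/\mathcal L$ and $|a_d|\ge X/\mathcal L$;
- the squarefull part of $a_d$ is at most $\mathcal L$;
- $a_0/a_0'\le\mathcal L$.

For the last condition, note that $a_0/a_0'=n$ implies $n\mid a_0$ and $\mathrm{rad}(n)\mid a_d$, and that $\sum_n1/(n\,\mathrm{rad}(n))$ converges.

Let $z=x/y\ne0$ be in lowest terms, with $y\geq1$. Put
$$\sigma=a_0y^d(\psi(z)-1)\in\mathbb Z,\qquad D=\gcd(a_0',\sigma),\qquad g=\gcd(y,a_d).$$
Since $\sigma\equiv a_dx^d\pmod y$, the integers $D$ and $y$ are coprime.

For $p\nmid a_d$, we claim that
$$G_p(z)\ge\log^+|z|_p+\frac{k\log p}{d-1},\qquad k=v_p(a_0'/D).$$
If $p\mid y$, this follows from (7). If $p\nmid y$ and $k=0$, it is trivial. If $p\nmid y$ and $k>0$, then $|\psi(z)|_p=p^k$, and (7) gives
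$$dG_p(z)=G_p(\psi(z))\ge\Big(k+\frac k{d-1}\Big)\log p.$$
This proves the claim.

If $p$ divides $a_d$ exactly once and $p\mid y$, then (7) gives $G_p(z)\ge\log^+|z|_p-(\log p)/(d-1)$. If $p$ divides $a_d$ exactly once and $p\nmid y$, we use $G_p\ge0$. At all remaining places we use (8). Adding these bounds gives
$$\hat h_\psi(z)\ge\frac1{d-1}\log\frac{X\,H(z)^{d-1}}{gD}-O(\log\mathcal L).\tag{20}$$

We now count the $\psi$ for which $gD>\mathcal L^4H(z)^2$ for some $z\ne0$. Since $g\le H(z)$ and $D\le X$, such a point has $H(z)\le X$.

Fix $x,y,g,D$. The coefficient of $a_1$ in $\sigma$ is $xy^{d-1}$. So the conditions $g\mid a_d$, $D\mid a_0$ and $D\mid\sigma$ leave $O\big(X^d\gcd(x,D)/(gD^2)\big)$ coefficient vectors. Also, $\sum_{D>Y}\gcd(x,D)/D^2\ll\tau(|x|)/Y$. Summing over $D>\mathcal L^4H(z)^2/g$, over $g\mid y$, and over $x,y$, we find that the number of such $\psi$ is
$$\ll\frac{X^d}{\mathcal L^4}\sum_{1\le x,y\le X}\frac{\tau(x)\tau(y)}{\max(x,y)^2}\ll\frac{X^d}{\mathcal L}.$$

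Discard these polynomials too. Since $d\ge3$, (20) now gives
$$\hat h_\psi(z)\ge\frac{\log X}{d-1}-O(\log\log X)\qquad\text{for all }z\in\mathbb Q^\times.$$
We also have $\hat h_\psi(0)=\hat h_\psi(1)/d$. This gives the lower bound for $\lambda_1$, and shows that $0$ is not preperiodic when $X$ is large. An independent point of $\mathbb Q^m$ has distinct coordinates, so one of them is nonzero. This gives the lower bound for $\lambda_m$.

The upper bounds are due to [LM]. Their Lemma 2.8 states that $\hat h_\psi(z)\le h(z)+\log(dX)/(d-1)$. Taking $z=1$ bounds $\lambda_1\le\hat h_\psi(0)$ as required.

Their Lemma 4.3 states that, when $0$ is not preperiodic, $(1/p_1,\dots,1/p_m)$ is independent for any distinct primes $p_i\nmid a_0a_d$. Since $|a_0a_d|\le X^2$, Chebyshev's bound lets us choose $p_i\ll_m\log X$. This bounds $\lambda_m$ as required. ∎
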